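# A characterization of operator Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a function on the line, on the circle, or on a closed subset of either, to be operator Lipschitz. The condition counts the disjoint annuli on which the divided difference is far, in mean square, from that of a function $\alpha z-\gamma/(z-\lambda)$. The same condition describes commutator Lipschitz functions of normal operators on every closed subset of the plane. We deduce a Wiener–Lévy theorem for divided differences, an inverse function theorem, and the sharpness of the Aleksandrov–Peller–Potapov–Sukochev estimate for operator moduli of continuity.

## 1. Introduction

Let $F\subset\mathbb C$ be closed and let $f$ be continuous on $F$. Write $\|f\|_{\rm OL(F)}$ and $\|f\|_{\rm CL(F)}$ for the best constants in
$$\|f(N_1)-f(N_2)\|\le C\|N_1-N_2\|,\qquad \|f(N)T-Tf(N)\|\le C\|NT-TN\|.$$
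Here $N,N_1,N_2$ are normal operators with spectra in $F$, and $T$ is bounded. If the respective constant is finite, $f$ is called *operator Lipschitz* or *commutator Lipschitz*. The two constants coincide when $F$ lies on a line or a circle [4].

The class ${\rm OL}(\mathbb R)$ is also the class of functions that preserve trace class perturbations [4], and the exact domain of the Lifshits–Krein trace formula [12].

### 1.1. Previous results

Farforovskaya showed that Lipschitz functions need not be operator Lipschitz, and McIntosh and Kato showed that $|x|$ is an example (see [4]). Operator Lipschitz functions are differentiable [9], but need not be $C^1$ [10].

Peller proved that $B^1_{\infty1}\subset{\rm OL}\subset B^1_{11,\rm loc}$ and found stronger necessary conditions (see [11], [4]). Arazy, Barton and Friedman [6], and later Aleksandrov (see [4]), improved the sufficient condition. Aleksandrov, Peller, Potapov and Sukochev [5] extended the Besov sufficient condition to normal operators.

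In the Schatten classes $S_p$, $1<p<\infty$, the ordinary Lipschitz condition suffices [14], and there is a weak type estimate at $p=1$ [8]. For the operator norm and the trace norm, the known equivalent conditions are reformulations: the divided difference must be a Schur multiplier, or must factor through a Hilbert space. To my knowledge, no function-theoretic condition was known to be both necessary and sufficient; see the surveys [4], [13].

### 1.2. The criterion

An *annulus* is a set $\{z\in\mathbb C: r\le|z-a|\le s\}$ with $s>0$ and $0\le r\le s/2$. We call $s$ its radius. Closed discs are annuli.

Let $\mu$ be a positive measure with finite support $X\subset\mathbb C$. A *Loewner kernel* on $X$ is a function $L$ on $X\times X$ such that $(z-w)L(z,w)=f(z)-f(w)$ for some $f$. Its diagonal values are arbitrary. A *model* on $E\subset X$ is a kernel
$$R(z,w)=\alpha+\frac{\gamma}{(z-\lambda)(w-\lambda)},\qquad \alpha,\gamma\in\mathbb C,\quad\lambda\in\mathbb C\setminus E.$$
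Put
$$\beta(E)=\inf_R\Big(\iint_{E\times E}|L-R|^2\,d\mu\,d\mu\Big)^{1/2},$$
and write $\beta(A)=\beta(A\cap X)$ for an annulus $A$. Define
$$\mathcal N(t)=\text{the largest number of pairwise disjoint annuli $A$ with }\beta(A)>t .$$

For a function $f$, let $f[z,w]=(f(z)-f(w))/(z-w)$, with $f[z,z]=0$. When $L=f[\cdot,\cdot]$, we write $\mathcal N_{f,\mu}$ for $\mathcal N$. The symbol $\asymp$ means equivalence up to absolute constants.

**Theorem A.** *For every closed $F\subset\mathbb C$ and every Lipschitz function $f$ on $F$,*
$$\|f\|_{\rm CL(F)}\asymp\|f\|_{\rm Lip}+\sup_\mu\int_0^\infty\mathcal N_{f,\mu}(t)\,dt,$$
*where $\mu$ runs over finitely supported probability measures on $F$. In particular, if $F$ lies on a line or a circle, then $f$ is operator Lipschitz if and only if this supremum is finite.*

The Lipschitz condition alone gives $\mathcal N_{f,\mu}(t)\le\|f\|_{\rm Lip}/t$, which just fails to be integrable at $0$. The theorem also holds with any diagonal values bounded by $\|f\|_{\rm Lip}$, for example $f[z,z]=f'(z)$.

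Theorem A follows from a formula for the trace norm of an arbitrary weighted Loewner matrix. Let $\|\cdot\|_p$ denote the $S_p$ norm of an integral operator on $L^2(\mu)$.

**Theorem B.** *For every finitely supported positive measure $\mu$ on $\mathbb C$ and every Loewner kernel $L$,*
$$\|L\|_1\asymp\|L\|_2+\int_0^\infty\mathcal N(t)\,dt .$$

Both the annuli and the pole are needed.

- With discs only, $f(x)=|x|$ with diagonal $\operatorname{sgn}x$ would have $\mathcal N\le1$.
- Take $L=1/(zw)$ and $\mu=\sum_{j=1}^n4^{-j}\delta_{2^{-j}}$. Then $\|L\|_1=n$, but with constant models only, the integral would be at least $cn\log n$.

### 1.3. Applications

Let $\|K\|_{\mathfrak M}$ denote the supremum of the Schur multiplier norms of the finite submatrices of a kernel $K$.

**Theorem C.** *Let $\Psi:\mathbb C\to\mathbb C$ be $C^\infty$ in the real sense, with $\Psi(0)=0$. If $\|f\|_{\rm Lip}\le1$, then*
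$$\|\Psi(f[\cdot,\cdot])\|_{\mathfrak M}\le C_\Psi\|f\|_{\rm CL(F)} .$$

For general Schur multipliers even inversion fails, by the Wiener–Pitt phenomenon for kernels $\varphi(x-y)$.

A closed set $F$ is a *Fuglede set* if $\bar z\in{\rm CL}(F)$, or equivalently if ${\rm OL}(F)={\rm CL}(F)$. Compact $C^2$ curves are known examples [10], [4]. Theorem A with $f=\bar z$ characterizes all Fuglede sets. For graphs there is a simpler answer.

**Corollary D.**

1. *If $f\in{\rm CL}(F)$ and $|f(z)-f(w)|\ge c|z-w|$ for some $c>0$, then $f^{-1}\in{\rm CL}(f(F))$. In particular, if $f:\mathbb R\to\mathbb R$ is operator Lipschitz and $\inf f'>0$, then $f^{-1}$ is operator Lipschitz.*
2. *The graph of a real Lipschitz function $\varphi$ on a closed subset of $\mathbb R$ is a Fuglede set if and only if $\varphi$ is operator Lipschitz.*

For $f$ on $\mathbb R$, let $\Omega_f(\delta)$ be the supremum of $\|f(A)-f(B)\|$ over self-adjoint $A,B$ with $\|A-B\|\le\delta$. Let $\omega$ be a modulus of continuity. If $|f(x)-f(y)|\le\omega(|x-y|)$, then
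$$\Omega_f(\delta)\le C\omega_*(\delta),\qquad\omega_*(\delta)=\delta\int_\delta^\infty\omega(t)t^{-2}dt .$$
This is proved in [1] and extended to normal operators in [5]. Its sharpness was left open in [2]. For $\omega(t)=t^\alpha$ it gives a constant $C(1-\alpha)^{-1}$, while the lower bound in [3] is $c(1-\alpha)^{-1/2}$.

**Theorem E.** *For every modulus of continuity $\omega$ and every $\delta>0$,*
$$\sup\{\Omega_f(\delta):\ |f(x)-f(y)|\le\omega(|x-y|)\}\asymp\omega_*(\delta).$$
*In particular, the best operator Hölder constant has order $(1-\alpha)^{-1}$, for both self-adjoint and normal operators.*

On sets that are not Fuglede sets, such as $\mathbb C$ itself, ${\rm OL}(F)$ is larger than ${\rm CL}(F)$. We do not characterize that larger class.

**Sources of ideas.** The function $\mathcal N$ is in the spirit of the adaptive partitions of Birman and Solomyak, and of the counting functions of Edmunds, Evans and Harris for Hardy operators. The low-rank structure of separated blocks is standard [7]. Lemma 3 is a Euclidean thick–thin decomposition. Random cuts are familiar from the work of Nazarov, Treil and Volberg. The main new argument is the induction in Section 4, based on the functional $3\|Y\|_1-\|Y\|_2$.

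## 2. Notation, and reduction to Theorem B

The letters $C,c$ denote positive absolute constants, which may change from line to line. Closed discs are written $\bar B(a,r)$.

We identify a kernel $K$ with the matrix $(\mu(z)^{1/2}K(z,w)\mu(w)^{1/2})$, and a function $k$ with the vector $(\mu(z)^{1/2}k(z))$. We write $K_{E,E'}$ for the restriction of $K$ to $E\times E'$, and $K_E=K_{E,E}$. The symbol $1_E$ denotes both an indicator function and the corresponding projection.

Loewner kernels are complex symmetric, and models are Loewner kernels of rank at most $2$. The function $\beta$ is monotone under inclusion and vanishes on singletons. We shall use one elementary fact.

**(G)** If $A$ is an annulus of radius $s$, $z\in A$ and $0<\ell\le s/2$, then $A$ contains a closed disc of diameter $\ell$ containing $z$.

Indeed, take as its diameter a radial segment in $A$ through $z$.

It is known [4, §3.3] that
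$$\|f\|_{\rm CL(F)}\le\|f[\cdot,\cdot]\|_{\mathfrak M}\le2\|f\|_{\rm CL(F)}.\tag{1}$$
By duality, $\|K\|_{\mathfrak M}$ is the supremum of the trace norms of the matrices $(\xi_zK(z,w)\zeta_w)$ over finitely supported unit vectors $\xi,\zeta$. Taking $\mu=(|\xi|^2+|\zeta|^2)/2$ gives
$$\sup_\mu\|K\|_1\le\|K\|_{\mathfrak M}\le2\sup_\mu\|K\|_1,\tag{2}$$
with suprema over finitely supported probability measures.

For such measures, $\|f[\cdot,\cdot]\|_2\le\|f\|_{\rm Lip}\le\|f\|_{\rm CL(F)}$. Also, a diagonal kernel bounded by $\|f\|_{\rm Lip}$ has trace norm at most $\|f\|_{\rm Lip}$. So Theorem B implies Theorem A, with any such diagonal.

In Sections 3 and 4 we fix $X$, $\mu$ and $L$.

## 3. The upper bound for the trace norm

Call two sets $E,E'$ *separated* if, possibly after interchanging them, there are $a\in\mathbb C$ and $s>0$ with $|z-a|\le s$ on $E$ and $|w-a|\ge2s$ on $E'$.

**Lemma 1.** *Let $Y$ be a kernel on $E\times E'$, with $E,E'$ separated. If $(z-w)Y(z,w)$ has rank at most $d$, then $\|Y\|_1\le3\sqrt d\,\|Y\|_2$.*

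*Proof.* The kernel $Y_0=\frac{w-z}{w-a}Y$ has rank at most $d$, and $|Y_0|\le\frac32|Y|$. In the expansion
$$Y=\sum_{j\ge0}\Big(\frac{z-a}{w-a}\Big)^jY_0,$$
the $j$th term has trace norm at most $2^{-j}\|Y_0\|_1\le2^{-j}\sqrt d\,\|Y_0\|_2$. ∎

**Lemma 2.** *For $t>0$ there is a set of at most $C\mathcal N(t)$ points, disjoint from $X$, that meets every annulus with $\beta>t$.*

*Proof.* Each such annulus contains two points of $X$, so their radii are bounded below. Choose one, $A_1$, whose radius $s_1$ is at most twice the infimum. Discard all annuli meeting $A_1$, and repeat. The process ends after at most $\mathcal N(t)$ steps.

By (G), each annulus discarded at step $i$ contains a disc of diameter $s_i/4$ inside $\bar B(a_i,2s_i)$, where $a_i$ is the centre of $A_i$. Take a square lattice of mesh $s_i/10$ that avoids $X$. It has at most $C$ points in $\bar B(a_i,2s_i)$, and these meet all such discs. ∎

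**Lemma 3.** *To each nonempty finite $Z\subset\mathbb C\setminus X$ one can assign a partition $\mathcal P(Z)$ of $X$ with the following properties.*

- (a) $\#\mathcal P(Z)\le C\,\#Z$.
- (b) *Each $P\in\mathcal P(Z)$ lies in an annulus $P^*$ disjoint from $Z$, and $X\setminus P^*$ splits into two sets, each separated from $P$.*
- (c) *If $Z\subset Z'$, each member of $\mathcal P(Z')$ meets at most $C$ members of $\mathcal P(Z)$.*

*Proof.* Put $d(z)=\operatorname{dist}(z,Z)$. The *Whitney squares* are the maximal half-open dyadic squares $S$ with $10\operatorname{diam}S\le\operatorname{dist}(S,Z)$. They partition $\mathbb C\setminus Z$, and on $S$ we have $10\operatorname{diam}S\le d\le22\operatorname{diam}S$.

For nonempty $V\subset Z$, the *neck* $O_V$ is the set of $z$ such that
$$100|v-v'|<|z-v|\quad\text{and}\quad100|z-v|<|z-e|\qquad(v,v'\in V,\ e\in Z\setminus V).$$
When $V=Z$, only the first inequality is required. If $z\in O_V$, then $V$ lies within $1.01\,d(z)$ of $z$, and $Z\setminus V$ lies farther than $100\,d(z)$ from $z$.

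For $a\notin Z$, let $D_a=\bar B(a,d(a)/2)$. If $O_V$ meets $D_a$, it follows that $V=Z\cap\bar B(a,3d(a))$. Thus distinct necks are disjoint, and $D_a$ meets at most one neck. It also meets at most $C$ Whitney squares.

Let $\mathcal P(Z)$ consist of the nonempty sets among $X\cap O_V$ and $X\cap S\setminus\bigcup_VO_V$.

(a) If $O_V\ne\emptyset$, then $\operatorname{dist}(V,Z\setminus V)>\operatorname{diam}V$. Any two such sets $V$ are therefore nested or disjoint, so there are at most $2\,\#Z$ of them.

To count squares, order $Z$ as $z_1,z_2,\dots$, where each $z_i$ is a point farthest from its predecessors. Let $\rho_i$ be its distance from them, with $\rho_1=\infty$. The sequence $\rho_i$ is nonincreasing.

Suppose $z\in S$ lies in no neck, and put $d=d(z)$. The set $V=Z\cap\bar B(z,200d)$ has diameter at least $d/100$, since otherwise $z\in O_V$. Every point of $Z$ is within $d/300$ of some $z_i$ with $\rho_i\ge d/300$. Hence two distinct such points lie within $201d$ of $z$. The later one satisfies $d/300\le\rho_i\le402d$.

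So $S$ has diameter comparable to $\rho_i$ and lies within $C\rho_i$ of $z_i$. Each $i$ accounts for at most $C$ squares.

(b) For $P=X\cap O_V$, choose $a\in V$, and let $r,s$ be the minimum and maximum of $|z-a|$ on $P$. For a member coming from a square $S$, let $a$ be the centre of $S$, $r=0$ and $s=\operatorname{diam}S$. In both cases $P^*=\{r/2\le|z-a|\le2s\}$ avoids $Z$. Its hole and its exterior are each separated from $P$.

(c) It suffices to place each member of $\mathcal P(Z')$ inside a neck of $Z$ or a disc $D_a$. A Whitney square of $Z'$ lies in $D_a$ for any of its points $a$.

Now consider the neck of $Z'$ defined by $V'\subset Z'$. If $V'\cap Z\neq\emptyset$, it lies in $O_{V'\cap Z}$. Otherwise take $a\in V'$. Every $z$ in this neck satisfies $100|z-a|<|z-a|+d(a)$, so $z\in D_a$. ∎

**Proof of the upper bound in Theorem B.** Assume $L\ne0$ and put $t_k=2^{-k}\|L\|_2$. By Lemma 2 there are nonempty sets $Z_1\subset Z_2\subset\cdots$, disjoint from $X$, such that $Z_k$ meets every annulus with $\beta>t_k$ and
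$$\#Z_k\le1+C\sum_{j=1}^k\mathcal N(t_j).$$
Let $\mathcal P_k=\mathcal P(Z_k)$. For $P\in\mathcal P_k$ we have $\beta(P^*)\le t_k$. Choose a model $R_P$ on $P^*\cap X$ with
$$\|(L-R_P)_{P^*\cap X}\|_2\le2t_k.$$
The annulus $P^*$ and the model $R_P$ may depend on $k$. For $k=0$, take $\mathcal P_0=\{X\}$, a disc $X^*\supset X$, and $R_X=0$. Define
$$T_k(z,w)=\sum_{P\in\mathcal P_k}1_P(z)1_{P^*}(w)(L-R_P)(z,w).$$
Then $T_0=L$, and $T_k\to0$ because $X$ is finite.

Let $P\in\mathcal P_k$ and $Q\in\mathcal P_{k+1}$. On the rows $z\in P\cap Q$,
$$T_k-T_{k+1}=\begin{cases}R_Q-R_P,&w\in P^*\cap Q^*,\\ L-R_P,&w\in P^*\setminus Q^*,\\ R_Q-L,&w\in Q^*\setminus P^*,\\0&\text{otherwise.}\end{cases}\tag{3}$$
Each block has Hilbert–Schmidt norm at most $4t_k$. The first has rank at most $4$. The second and third each split into two separated blocks, to which Lemma 1 applies with $d=2$. So these rows contribute at most $Ct_k$ to the trace norm.

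By Lemma 3, at most $C\,\#Z_{k+1}$ pairs $P,Q$ intersect. Therefore
$$\|L\|_1\le C\sum_{k\ge0}t_k\,\#Z_{k+1}\le C\Big(t_0+\sum_{j\ge1}t_j\mathcal N(t_j)\Big)\le C\Big(\|L\|_2+\int_0^\infty\mathcal N(t)\,dt\Big).\qquad∎$$

## 4. The lower bound for the trace norm

Put
$$\Phi(Y)=3\|Y\|_1-\|Y\|_2 .$$
This functional is nonnegative, and it is $4$-Lipschitz for the trace norm.

We first show that passing to diagonal blocks cannot increase its total value. If that value hardly decreases, all the blocks must look alike. For a Loewner kernel and a suitable partition, one block must then be close to a model, and subtracting that model gives a definite decrease. These decreases will pay for the annuli counted by $\mathcal N$.

### 4.1. Diagonal blocks

For a symmetric kernel $Y$ on $E$ with $\|Y\|_2=1$, define a probability measure on $E$ by
$$m(S)=\|Y_{S,E}\|_2^2=\|Y_{E,S}\|_2^2 .$$

**Lemma 4.** *For such $Y$ and a partition $E=\bigsqcup E_i$, put $\Delta=\Phi(Y)-\sum_i\Phi(Y_{E_i})$. Then $\Delta\ge0$. Moreover, for every contraction $T$ and every $i$,*
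$$\Big|\,\|TY1_{E_i}\|_2^2-m(E_i)\|TY\|_2^2\,\Big|\le\sqrt{2\Delta}.\tag{4}$$

*Proof.* We first show that every rectangular matrix $V$ satisfies
$$\Phi(V^{\mathsf T}V)\le3\|V\|_2^2-\|VV^*\|_2.\tag{5}$$
Put $K=V^{\mathsf T}V$, $g=\|VV^*\|_2$ and $\varepsilon=\|V\|_2^2-\|K\|_1$. Choose a unitary $W$ with $KW\ge0$, and define $G,H$ by $G+H=\bar V$ and $G-H=VW$. Then
$$G^*G-H^*H=KW,\qquad\|G\|_2^2+\|H\|_2^2=\|V\|_2^2.$$
Taking the trace gives $2\|H\|_2^2=\varepsilon$. Hence
$$\sigma:=\|G^*G+H^*H\|_2=\|KW+2H^*H\|_2\le\|K\|_2+\varepsilon .$$
Both matrices $(G\pm H)^*(G\pm H)$ have Hilbert–Schmidt norm $g$, and $\|G\|^2\le\|V\|^2\le g$. By the parallelogram law,
$$g^2=\sigma^2+\|G^*H+H^*G\|_2^2\le\sigma^2+2g\varepsilon.$$
Since $\sigma\le g$, we get $g\le\sigma+2\varepsilon\le\|K\|_2+3\varepsilon$. This is (5).

By Takagi's factorization, $Y=U^{\mathsf T}U$, where $UU^*=D$ is the diagonal matrix of singular values of $Y$. Let $U_i$ consist of the columns of $U$ indexed by $E_i$, and put $D_i=U_iU_i^*$. Then
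$$Y_{E_i}=U_i^{\mathsf T}U_i,\qquad\sum_iD_i=D,\qquad m(E_i)=\operatorname{tr}(DD_i)\le\|D_i\|_2\le1 .$$
Applying (5) to each $U_i$ gives
$$\Delta\ge\sum_i\|D_i\|_2-1=\sum_i\big(\|D_i\|_2-m(E_i)\big).$$
All terms of the last sum are nonnegative. Hence $\Delta\ge0$ and
$$\|D_i-m(E_i)D\|_2^2=\|D_i\|_2^2-m(E_i)^2\le2\Delta .$$
The left side of (4) equals $|\operatorname{tr}(J(D_i-m(E_i)D))|$, where $J=\bar UT^*TU^{\mathsf T}$. Since $0\le J\le D$, we have $\|J\|_2\le1$, and (4) follows. ∎

### 4.2. Two distant sets

Fix $\eta=10^{-6}$. Consider nonempty sets $Q,Q'\subset E$ such that, for some $a\in\mathbb C$ and $r>0$,
$$|z-a|\le r\ \text{ on }Q,\qquad|w-a|\ge r/\eta\ \text{ on }Q'.\tag{6}$$
Let $\Pi$ be the orthogonal projection of $L^2(Q)$ onto the constants. Let $\Pi'$ be the orthogonal projection of $L^2(Q')$ onto the multiples of $k(w)=1/(w-a)$.

**Lemma 5.** *There are $\kappa,\kappa'>0$ with $\kappa\kappa'=\eta$ such that every Loewner kernel $Y$ on $E$ satisfies*
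$$\|(1-\Pi)Y_{Q,Q'}\|_2\le4\kappa\|Y_Q\|_2+4\eta\|Y_{Q,Q'}\|_2,$$
$$\|(1-\Pi')Y_{Q',Q}\|_2\le4\kappa'\|Y_{Q'}\|_2+4\eta\|Y_{Q',Q}\|_2 .$$

*Proof.* Assume $a=0$. Put $\kappa=r\|k\|_{L^2(Q')}/\mu(Q)^{1/2}$ and $\kappa'=\eta/\kappa$. For $z,z'\in Q$ and $w,w'\in Q'$, the definition of a Loewner kernel gives
$$Y(z,w)-Y(z',w)=\frac{z-z'}{z-w}\big(Y(z,z')-Y(z',w)\big),$$
$$Y(w,z)-\frac{w'}wY(w',z)=\frac{w-w'}{w-z}\Big(Y(w,w')-\frac zwY(w',z)\Big).$$

For fixed $z'$, the kernel subtracted in the first line is annihilated by $1-\Pi$. The right side has modulus at most
$$4r|k(w)||Y(z,z')|+4\eta|Y(z',w)|.$$
Take the $L^2$ norm in $(z,w)$, and then the quadratic mean in $z'$ with respect to $\mu/\mu(Q)$. This proves the first inequality.

For fixed $w'$, the kernel subtracted in the second line is annihilated by $1-\Pi'$. The right side has modulus at most
$$4\eta|w'|\big(r^{-1}|Y(w,w')|+|k(w)||Y(w',z)|\big).$$
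Take the $L^2$ norm in $(w,z)$, and then the quadratic mean in $w'$ with respect to $|k|^2\mu/\|k\|^2_{L^2(Q')}$. This proves the second inequality. ∎

**Lemma 6.** *For each $c_0>0$ there is $c_1>0$ with the following property. In Lemma 4, let $Y$ be a Loewner kernel, and suppose that the partition contains either*

- *a singleton $Q$ with $m(Q)\ge c_0$, or*
- *two sets $Q,Q'$ satisfying (6), with $m(Q),m(Q')\ge c_0$.*

*If $\Delta<c_1$, then one of these sets, $S$, carries a kernel $M$ with*
$$\Phi(Y_S-M)+\|M\|_1\le\Phi(Y_S)-c_1.\tag{7}$$
*Here $M$ is constant if $S=Q$, and is a multiple of $(z-a)^{-1}(w-a)^{-1}$ if $S=Q'$.*

*Proof.* Write $o(1)$ for quantities that tend to $0$ with $\Delta$, at a rate depending only on $c_0$. Put $p=m(Q)$. By (4) with $T=1_Q$, we have $\|Y_Q\|_2=p+o(1)$. In the singleton case, take $M=Y_Q$. The left side of (7) is then $\Phi(Y_Q)-\|Y_Q\|_2$, which suffices.

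In the other case put $p'=m(Q')$. Taking $T=1_{Q'}$, $1_Q$ and $(1-\Pi)1_Q$ in (4) gives
$$\|Y_{Q'}\|_2=p'+o(1),\qquad\|Y_{Q,Q'}\|_2=\sqrt{pp'}+o(1),$$
$$\|(1-\Pi)Y_Q\|_2=\sqrt{p/p'}\,\|(1-\Pi)Y_{Q,Q'}\|_2+o(1).$$
The last relation also holds with primed and unprimed symbols interchanged.

The numbers $\kappa\sqrt{p/p'}$ and $\kappa'\sqrt{p'/p}$ have product $\eta$, so one of them is at most $\sqrt\eta$. If it is the first, Lemma 5 gives
$$\|(1-\Pi)Y_Q\|_2\le4(\sqrt\eta+\eta)p+o(1).$$
If it is the second, the same holds with primes. Thus, for small $\Delta$, there is $S\in\{Q,Q'\}$ whose projection $\Pi_S$ satisfies
$$\|(1-\Pi_S)Y_S\|_2\le y/100,\qquad y:=\|Y_S\|_2\ge c_0/2 .$$

Put $M=\Pi_SY_S\Pi_S^{\mathsf T}$, which has the required form. Decompose $Y_S$ into four corners, using $\Pi_S$ on the left and $\Pi_S^{\mathsf T}$ on the right. By symmetry, each off-diagonal corner has rank at most one and norm at most $y/100$. Also $0.98y\le\|M\|_1\le y$.

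The trace norms of the two diagonal corners sum to at most $\|Y_S\|_1$. Therefore
$$\|Y_S-M\|_1\le\|Y_S\|_1-\|M\|_1+0.02y\le\|Y_S\|_1-0.96y .$$
It follows that
$$\Phi(Y_S-M)+\|M\|_1\le3\|Y_S\|_1-1.88y=\Phi(Y_S)-0.88y.\qquad∎$$

### 4.3. One splitting step

We now regard a model as a triple $R=(\alpha,\gamma,\lambda)$, and define
$$\mathcal B(E,R)=\Phi\big((L-R)_E\big)+|\gamma|\int_E\frac{d\mu(z)}{|z-\lambda|^2}.$$
The last term is the trace norm of the pole term of $R$. By Lemma 4, every partition of $E$ satisfies
$$\sum_i\mathcal B(E_i,R)\le\mathcal B(E,R).\tag{8}$$

A *random circle* has a fixed centre and a radius uniformly distributed on some interval $[\rho,2\rho]$. A partition is *cut out* by some circles if any two points that are not on these circles, and that none of them separates, lie in the same part.

**Lemma 7.** *Let $\#E\ge2$, let $R$ be a model on $E$, and suppose $b=\|(L-R)_E\|_2>0$. There is a random partition of $E$ into proper subsets $E_i$ that either splits off one fixed point or is cut out by at most three random circles. For every outcome:*

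- (i) $\beta(E_i)\le(1-c)b$ *for all $i$;*
- (ii) *there are models $R_i$ on $E_i$ with* $\sum_i\mathcal B(E_i,R_i)\le\mathcal B(E,R)-cb$.

*Proof.* By homogeneity assume $b=1$. Put $Y=(L-R)_E$, and let $m$ be the associated measure. We construct a partition satisfying the hypothesis of Lemma 6 with an absolute $c_0$. Let $\rho>0$ be the smallest radius with $m(\bar B(\lambda,\rho))\ge1/3$.

*Case 1: $m\{|z-\lambda|>2\rho/\eta\}\ge1/3$.* Put $a=\lambda$ and choose $r$ uniformly in $[\rho,2\rho]$. Partition $E$ into
$$Q=E\cap\bar B(a,r),\qquad Q'=E\setminus\bar B(a,r/\eta),$$
and the remainder.

*Case 2: otherwise.* Then $m\{\rho\le|z-\lambda|\le2\rho/\eta\}\ge1/3$. Covering this set by boundedly many discs, we find $B_0=\bar B(z_0,\rho/100)$ with $|z_0-\lambda|\ge\rho$ and $m(B_0)\ge c$. Let $m_0$ be the restriction of $m$ to $B_0$. If one point carries at least half of $m_0$, split it off.

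If not, let $\ell>0$ be the smallest radius of a closed disc carrying at least half of $m_0$. Cover such a disc by boundedly many discs of radius $\eta\ell/4$. One of them, with centre $a$ say, has $m_0$-measure at least $c$.

Choose $r$ uniformly in $[\eta\ell/4,\eta\ell/2]$. Since $r/\eta<\ell$, more than half of $m_0$ lies outside $\bar B(a,r/\eta)$. Let $B$ be the closed disc centred at $z_0$ with radius uniform in $[\rho/100,\rho/50]$. Partition $E$ into
$$Q=E\cap B\cap\bar B(a,r),\qquad Q'=(E\cap B)\setminus\bar B(a,r/\eta),$$
and the remainder.

In every case, each part is a singleton or satisfies $\beta(E_i)^2\le m(E_i)\le1-c_0$. This proves (i).

For (ii), apply Lemma 6. If $\Delta\ge c_1$, keep $R$ on all parts. Otherwise keep $R$ on all parts except $S$.

If $S=Q$, or if we are in Case 1, then $R+M$ is a model with pole $\lambda$. By (7), $\mathcal B(S,R+M)\le\mathcal B(S,R)-c_1$.

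It remains to treat $S=Q'$ in Case 2. Put $h(z)=1/(z-\lambda)$. On $B$ we have $|h-h(z_0)|\le|h|/50$. Hence, on $S\times S$,
$$\|h(z)h(w)-h(z_0)^2\|_1\le\tfrac1{20}\|h\|_{L^2(S)}^2 .$$
Use the model $R'=\alpha+\gamma h(z_0)^2+M$, whose pole is $a$. Since $\Phi$ is $4$-Lipschitz,
$$\mathcal B(S,R')\le\Phi(Y_S-M)+\tfrac15|\gamma|\|h\|^2_{L^2(S)}+\|M\|_1\le\mathcal B(S,R)-c_1 .$$
Together with (8), this proves (ii). ∎

**Lemma 8.** *A random circle meets on average at most $C\sqrt n$ members of any family of $n$ disjoint annuli.*

*Proof.* Let the circle have centre $a$ and radius in $[\rho,2\rho]$. Only annuli meeting $\bar B(a,2\rho)$ matter. For such an annulus $A$, let $\ell_A$ be the smaller of $\rho$ and its radius. The circle meets $A$ with probability at most $2\ell_A/\rho$.

By (G), $A$ contains a disc of diameter $\ell_A/2$ inside $\bar B(a,3\rho)$. These discs are disjoint, so $\sum\ell_A^2\le C\rho^2$. Now apply the Cauchy–Schwarz inequality. ∎

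### 4.4. Proof of the lower bound in Theorem B

For each $j\in\mathbb Z$, fix a family $\mathcal A_j$ of $\mathcal N(2^j)$ disjoint annuli with $\beta>2^j$. For $E\subset X$, let $n_j(E)$ count the $A\in\mathcal A_j$ with $A\cap X\subset E$. By monotonicity, $n_j(E)=0$ unless $2^j<\beta(E)$. Put
$$W(E)=\sum_{2^j<\beta(E)}2^jn_j(E)\Big(1+\sqrt{2^j/\beta(E)}\Big).$$
The series converges because $n_j(E)\le\#X$.

We prove by induction on $\#E$ that, for a large absolute constant $C_*$,
$$W(E)\le C_*\,\mathcal B(E,R)\quad\text{for every model $R$ on $E$}.\tag{9}$$
This is trivial if $\beta(E)=0$, in particular for singletons. Suppose that $\beta(E)>0$.

Apply Lemma 7 twice: once to $R$, and once to a model that nearly attains $\beta(E)$. Let $\{E_i\}$ be the common refinement of the two partitions. Part (ii) for the first partition, together with (8), gives models $R_i$ with
$$\sum_i\mathcal B(E_i,R_i)\le\mathcal B(E,R)-c\beta(E).\tag{10}$$
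Part (i) for the second partition gives $\beta(E_i)\le(1+\theta)^{-2}\beta(E)$, with an absolute $\theta\in(0,1]$.

Write $n_j=n_j(E)$ and $\tau_j=\sqrt{2^j/\beta(E)}$. All sums over $j$ below are restricted to $\tau_j<1$. Among the annuli counted by $n_j$, let $x_j$ be the number for which $A\cap X$ lies in no single $E_i$.

Annuli are connected, so each of these meets one of at most six random circles or contains one of at most two fixed points. By Lemma 8, $\mathbb E\,x_j\le C\sqrt{n_j}$. Also,
$$\sum_iW(E_i)\ge\sum_j2^j(n_j-x_j)\big(1+(1+\theta)\tau_j\big).$$
Using $C\sqrt n-\theta\tau n\le C^2/(4\theta\tau)$, we obtain
$$\mathbb E\Big[W(E)-\sum_iW(E_i)\Big]\le\sum_j2^j\big(3\,\mathbb E\,x_j-\theta\tau_jn_j\big)\le C\sum_j\frac{2^j}{\tau_j}\le C'\beta(E).$$

Fix an outcome with $W(E)\le\sum_iW(E_i)+C'\beta(E)$. The induction hypothesis and (10) give
$$W(E)\le C_*\mathcal B(E,R)+(C'-cC_*)\beta(E).$$
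This proves (9) with $C_*=C'/c$.

Finally take $E=X$ and $R=0$:
$$\int_0^\infty\mathcal N(t)\,dt\le\sum_{j\in\mathbb Z}2^j\mathcal N(2^j)\le W(X)\le3C_*\|L\|_1 .$$
Since $\|L\|_2\le\|L\|_1$, Theorems B and A are proved. ∎

## 5. The Wiener–Lévy theorem

We shall repeat the argument of Section 3 with bounded approximants in place of the models.

**Lemma 9.** *Let $L$ be a Loewner kernel on $E$ with $|L|\le1$, and let $R$ be a model on $E$. There is a kernel $\tilde R$ of rank at most $20$ with $|\tilde R|\le20$ and $\|L-\tilde R\|_2\le2\|L-R\|_2$.*

*Proof.* If $\gamma=0$, take $\tilde R=\alpha$ when $|\alpha|\le2$, and $\tilde R=0$ otherwise.

If $\gamma\ne0$, write $R=u(z)u(w)-s^2$, where $u(z)=\sqrt\gamma/(z-\lambda)$ and $s^2=-\alpha$. Put
$$\rho=\min(\sqrt6,\,6/|s|),\qquad E_\pm=\{z\in E:|u(z)\mp s|\le\rho\},\qquad S=E\setminus(E_+\cup E_-).$$

*Rows in $E_+$.* Put $v=(u-s)/\rho$. Then $R=\rho s(v(z)+v(w))+\rho^2v(z)v(w)$. So $|R|\le18\max(1,|v(w)|)$ for $z\in E_+$. Define
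$$\tilde R=R\quad(w\in E_+),\qquad\tilde R=L-\frac{v(z)}{v(w)}(L-R)\quad(w\notin E_+).$$
In both cases $|\tilde R|\le20$ and $|L-\tilde R|\le|L-R|$. The first block has rank at most $2$. The second has rank at most $4$, because $v(w)-v(z)$ is $z-w$ times a rank-one kernel.

Treat the rows in $E_-\setminus E_+$ in the same way, with $-s$ in place of $s$. Define $\tilde R$ on $S\times(E_+\cup E_-)$ by symmetry. The ranks of all these blocks sum to at most $20$.

*The block $S\times S$.* Here we put $\tilde R=0$. On $S$ we have $|u^2-s^2|>\rho\max(\rho,|s|)=6$. Take three points of $S$, not necessarily distinct, labelled so that $|u_1|\le|u_3|$. Then
$$u_1^2-s^2=R_{12}+\frac{u_1}{u_3}(R_{13}-R_{23}).$$
So one of the three pairs has $|R|>2$, and hence $|L-R|>1$. Integrating over $S^3$ gives
$$\|L_S\|_2^2\le\mu(S)^2\le3\|L-R\|_2^2 .$$
Adding the errors on all blocks completes the proof. ∎

We also need the following standard observation.

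**(S)** If $K_1,\dots,K_q$ are finite matrices with ranks and entries bounded by $d$, and $H\in C^\infty(\mathbb C^q)$, then the entrywise function $H(K_1,\dots,K_q)$ has Schur multiplier norm at most $C(H,d)$.

To see this, choose a maximal-volume basis among the columns of each $K_i$. Cramer's rule gives $K_i(z,w)=\sum_{l\le d}u_{il}(z)v_{il}(w)$ with $|u_{il}|\le d$ and $|v_{il}|\le1$. So $H(K_1,\dots,K_q)=G(u(z),v(w))$ for a fixed smooth compactly supported $G$. Fourier inversion bounds the multiplier norm by a constant times $\|\hat G\|_{L^1}$.

**Proof of Theorem C.** Fix $\mu$ and put $L=f[\cdot,\cdot]$. Take the partitions and models from Section 3, and replace each $R_P$ by the kernel $\tilde R_P$ of Lemma 9, keeping the zero kernel at level $0$. Define
$$T_k=\sum_{P\in\mathcal P_k}1_P(z)1_{P^*}(w)\big(\Psi(L)-\Psi(\tilde R_P)\big).$$
Then $T_0=\Psi(L)$ and $T_k\to0$.

The blocks in (3) now have the form $\Psi(K)-\Psi(K')$, with $K,K'\in\{L,\tilde R_P,\tilde R_Q\}$. On each block $\|K-K'\|_1\le Ct_k$, by the rank bound or by Lemma 1 with $d=42$. There are smooth functions $H_1,H_2$ such that, entrywise,
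$$\Psi(K)-\Psi(K')=H_1(K,K')(K-K')+H_2(K,K')\overline{(K-K')}.$$

By (S), the kernels $H_i(K,K')$ have multiplier norm at most $C_\Psi$ on the first block of (3). On a separated block, possibly after transposition,
$$L=\frac{K_1}{1-K_2},\qquad K_1=\frac{f(w)-f(z)}{w-a},\qquad K_2=\frac{z-a}{w-a}.$$
These two kernels have rank at most $2$, with $|K_1|\le3/2$ and $|K_2|\le1/2$. So (S) applies there too, after a smooth cutoff in $K_2$.

Every block therefore has trace norm at most $C_\Psi t_k$. Summing as in Section 3, and then using the lower bound in Theorem B, gives
$$\|\Psi(L)\|_1\le C_\Psi\Big(\|L\|_2+\int_0^\infty\mathcal N(t)\,dt\Big)\le C'_\Psi\|L\|_1 .$$
Now apply (2) and (1). ∎

**Proof of Corollary D.** For part 1, normalize $\|f\|_{\rm Lip}\le1$. Choose a smooth $\Psi$ with $\Psi(0)=0$ and $\Psi(\zeta)=1/\zeta$ for $|\zeta|\ge c$. Then $f^{-1}[f(z),f(w)]=\Psi(f[z,w])$, and Theorem C and (1) apply.

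For part 2, let $E$ be the domain of $\varphi$ and $\Gamma$ its graph. The map $h(x)=x+i\varphi(x)$ is bi-Lipschitz from $E$ onto $\Gamma$, with inverse $(z+\bar z)/2$. By part 1, $h\in{\rm CL}(E)$ if and only if $h^{-1}\in{\rm CL}(\Gamma)$. The first condition says that $\varphi\in{\rm OL}(E)$. The second says that $\bar z\in{\rm CL}(\Gamma)$. ∎

## 6. Sharpness of the modulus of continuity estimate

The next lemma is known (compare [2, §5]). We include a proof for completeness.

**Lemma 10.** *If $X\subset\mathbb R$ is finite and its points are at mutual distance at least $1$, then $\|f[\cdot,\cdot]|_{X\times X}\|_{\mathfrak M}\le C\,\Omega_f(1)$.*

*Proof.* Let $A$ be multiplication by $x$ on $\ell^2(X)$, and let $T$ be a contraction. Put $S_{xy}=T_{xy}/(x-y)$ for $x\ne y$, and $S_{xx}=0$.

The function $x/\max(1,x^2)$ is the Fourier transform of an integrable function, so $\|S\|\le C$. Also $\|[A,S]\|\le2$, and $[f(A),S]$ is the Schur product of $f[\cdot,\cdot]$ and $T$.

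Let $H$ be the real or imaginary part of $S$. Then $\|[A,H]\|\le2$, and $H=\int h(s)e^{isH}ds$ for a fixed Schwartz function $h$. By subadditivity of $\Omega_f$,
$$\|[f(A),e^{isH}]\|=\|f(A)-f(e^{isH}Ae^{-isH})\|\le(1+2|s|)\,\Omega_f(1).$$
Integrating against $|h|$ proves the lemma. ∎

**Proof of Theorem E.** Only the lower bound needs proof. Rescale so that $\delta=1$, and assume $\omega(1)>0$. Fix a large absolute integer $q$.

Put $s_0=1$, and choose $s_k$ with $\omega(s_k)=q^k\omega(1)$ for as long as this is possible. Subadditivity gives $s_{k+1}>(q-1)s_k$. On $[s_k,s_{k+1})$ we have $\omega\le q\,\omega(s_k)$, where $s_{k+1}=\infty$ if $s_k$ is the last term. Hence
$$\omega_*(1)\le q\sum_k\omega(s_k)/s_k.\tag{11}$$

Fix $n$ such that $s_n$ is defined. Let $X$ consist of the numbers $x=\sum_{k=0}^nd_ks_k$ with digits $d_k\in\{0,\dots,5\}$, and put
$$f(x)=\sum_{k:\,d_k\ge3}\omega(s_k).$$
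If $k$ is the highest index at which the digits of $x$ and $x'$ differ, then
$$x-x'=s_k\big(d_k-d_k'+O(1/q)\big),$$
$$f(x)-f(x')=\omega(s_k)\big(1_{d_k\ge3}-1_{d_k'\ge3}+O(1/q)\big).$$
For large $q$, the points of $X$ are therefore at mutual distance at least $1$, and $|f(x)-f(x')|\le4\omega(|x-x'|)$. Extend $f$ to $\mathbb R$ with the same bound, by the formula $\min_{y\in X}(f(y)+4\omega(|x-y|))$.

Let $\mu$ be the uniform probability measure on $X$. Fixing the digits above $k$ gives $6^{n-k}$ clusters, each of mass $6^{k-n}$. They lie in pairwise disjoint discs. Within one cluster, on the rows with $d_k\ge3$ and the columns with $d_k'\le2$,
$$f[x,x']=\frac{\omega(s_k)}{s_k}\Big(\frac1{d_k-d_k'}+O(1/q)\Big).$$
The $3\times3$ Cauchy matrix $(1/(d-d'))$ is invertible, whereas models have rank at most $2$. So, for large $q$, each of these discs has
$$\beta\ge t_k:=c\,6^{k-n}\omega(s_k)/s_k.$$
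Consequently,
$$\mathcal N_{f,\mu}(t)\ge\max_k6^{n-k}1_{t<t_k}\ge\tfrac56\sum_{k=0}^n6^{n-k}1_{t<t_k}.$$
Theorem B, (2) and Lemma 10 now give $\Omega_f(1)\ge c\sum_{k\le n}\omega(s_k)/s_k$. Divide $f$ by $4$, take the supremum over $n$, and use (11). ∎
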